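# Generic gradient growth for smooth planar Euler flows, and the sharp rate of Lagrangian stretching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Yudovich's small-scale creation conjecture on the plane in the smooth category. For a dense $G_\delta$ set of Schwartz vorticities, $\|\nabla\omega(t)\|_{L^p}$ is unbounded for every $p\in[1,\infty]$. For an open dense set of nonnegative vorticities, it is at least $c\sqrt t$ at all large times. We also prove that every Euler flow in a disc, other than a rigid rotation, satisfies the sharp bound $\|D\Phi_t\|_{L^1}\ge ct$, with related results for convex domains and the torus.

## 1. Introduction

We study the two-dimensional Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega,$$
with flow map $\Phi_t$, so that $\omega(t)\circ\Phi_t=\omega_0$. Yudovich conjectured that the vorticity gradient grows without bound for a "substantial set" of flows (see [MSY]).

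### Previous results

Gradient growth is known through boundary mechanisms [N, MSY], near stable equilibria [DEJ, JYZ], and for perturbations of one-signed vorticity in the half-plane [CS]. Special solutions grow doubly exponentially [KS, CZ].

For general data of finite smoothness, Said [Sa], building on Shnirelman [Shn], obtained $t^{1/3}$ growth of $\Phi_t$ in a data-dependent norm of top order. The best general results are those of Alazard and Said [AS]:

* For generic $\omega_0\in W^{1,p}(\mathbb T^2)$, $p>2$, the $W^{1,p}$ norm of $\omega(t)$ is unbounded. The analogous statements hold in $C^1(\mathbb T^2)$, and in $H^s$, $s>1$, on $\mathbb T^2$ and (for finite energy) on $\mathbb R^2$.
* For every nonzero mean-zero $H^s$ vorticity on $\mathbb T^2$, or on $\mathbb R^2$ with compact support, $\sup_t\|D\Phi_t\|_{L^\infty}=\infty$.

These theorems give no rate. Moreover, the norm that grows has the same order as the norm defining genericity. They therefore do not decide whether the *gradient* of a generic *smooth* vorticity grows.

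### New results

Let $\mathcal S$ be the Schwartz space of $\mathbb R^2$, and $\mathcal S_+$ its cone of nonnegative functions. Put
$$N(\omega)=\sup_{|E|\le1}\int_E|\nabla\omega|.$$
Then $N(\omega)\le\|\nabla\omega\|_{L^p}$ for every $p\in[1,\infty]$.

**Theorem 1.** Consider the Euler equation on $\mathbb R^2$.

**(a)** The set of $\omega_0\in\mathcal S$ with $\sup_{t\ge0}N(\omega(t))=\infty$ is a dense $G_\delta$ in $\mathcal S$.

**(b)** There is a relatively open dense subset of $\mathcal S_+$ on which $\liminf_{t\to\infty}t^{-1/2}N(\omega(t))>0$.

The next theorem concerns all solutions. Here $\Omega$ is a smooth bounded domain, with $u$ tangent to $\partial\Omega$, or $\Omega=\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with $u$ of mean zero. Matrices carry the Frobenius norm, and
$$G(t)=\int_\Omega|D\Phi_t|\,dx .$$

**Theorem 2.** Let $\omega_0\in C^\alpha(\overline\Omega)$, $0<\alpha<1$. Below, $c>0$ depends on the solution.

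**(a)** If $\Omega$ is a disc and $\omega_0$ is not constant, then $G(t)\ge ct$ for all $t\ge0$.

**(b)** The same holds if $\Omega$ is convex and contained in a disc of radius $r$, $\omega_0\neq0$, and
$$|\Omega|^{-1/2}\Big|\int\omega_0\Big|<d_0:=\frac{\|u_0\|_2^2}{2r^2\|\omega_0\|_2}.$$
This includes every nonzero flow with zero circulation.

**(c)** If $\Omega=\mathbb T^2$ and $\omega_0\ne0$, then $G(t)\to\infty$ and $\frac1T\int_0^TG\ge cT^{1/3}$. Moreover $G(t)\ge ct$, unless $u(t_k)$ converges uniformly to a nonzero shear flow for some $t_k\to\infty$.

The linear rate is attained by steady circular flows and shear flows. By (a), the only closed geodesics in the group of area-preserving diffeomorphisms of the disc are rigid rotations (compare [KMS, Problem 10]).

**Corollary 3.** Let $X$ be $C^1$ or $W^{1,p}$, $2<p<\infty$ (with mean zero on $\mathbb T^2$). Let $g\ge1$ be continuous, with $g(t)=o(t)$ for the disc and $g(t)=o(t^{1/3})$ for $\mathbb T^2$. Then, for a dense $G_\delta$ set of $\omega_0\in X$,
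$$\limsup_{t\to\infty}\|\nabla\omega(t)\|_{L^1}/g(t)=\infty .$$

Theorem 2 uses the "rotation virial" found on $\mathbb T^2$ in [AS]. The main new ingredient is the following inequality. Rotation estimates in terms of the bi-Lipschitz constant are known [AIPS]; ours is linear and needs only the $L^1$ norm.

**Theorem 4.** Let $\Omega$ be a flat torus or a smooth bounded simply connected domain. Let $F$ be a smooth diffeomorphism of $\overline\Omega$ with $\det DF=1$, and let $\theta$ be a continuous real branch of $\arg\partial_zF$. Then
$$\inf_{c\in\mathbb R}\int_\Omega|\theta-c|\le C_\Omega\int_\Omega|DF| .$$

We do not prove Theorem 1 on compact domains. We also leave open the linear rate in Theorem 1(b) and in the exceptional case of Theorem 2(c).

We use the classical well-posedness theory and conservation laws [MB, MP]. In particular, $\omega_0\mapsto\omega(t)$ is continuous from $\mathcal S$ to $C^1_b$. On $\Omega$, convergence of the data in a Hölder norm implies $C^1$ convergence of the flows, locally uniformly in time.

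## 2. A winding estimate in the plane

Identify $\mathbb R^2=\mathbb C$. Write $\langle y\rangle=(1+|y|^2)^{1/2}$ and $D_\rho=\{|y|<\rho\}$. We often use
$$\int_A\frac{dy}{|y-z|}\le C|A|^{1/2}.\tag{1}$$

The idea is to surround a vortex by a faint C-shaped island $Q$ that almost fills a disc $B$ of radius about $R$. A particle in the vortex and a typical particle of $Q$ accumulate action at rates that differ by order $\log R$. If $\partial B$ and $\partial Q$ stayed short, topology would allow a difference of only order $\sqrt{\log R}$.

The action is the quantity behind the dilation virial of [Sha, AS]. Its relation to winding numbers goes back to Fathi's interpretation of the Calabi invariant (see [GG]).

**Proposition 5.** Given $\gamma>0$ and $K\ge1$, there is $R_0$ such that the following holds for $R\ge R_0$.

Let $u=\nabla^\perp\psi$ on $[0,T]\times\mathbb R^2$, where $\psi$ is continuous and $u$ and its spatial derivatives are bounded and continuous. Let $\Phi_t$ be its flow, and put $\sigma=\psi-\frac12y\cdot\nabla\psi$. Let $Q\subset B$ be smooth bounded Jordan domains, and let $E\subset B\setminus\overline Q$ be measurable. Assume that for all $t\in[0,T]$:

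* **(H1)** $\pi R^2\le|Q|\le|B|\le\pi R^2+K$, $\ |E|\ge1/K$, and $\int_E\langle\Phi_t\rangle\le K$.
* **(H2)** $|u(t,y)|\le K/\langle y\rangle+1/R$ for all $y$.
* **(H3)** $\gamma\log\langle y\rangle-K\le\sigma(t,y)\le K\langle y\rangle$ for $y\in\Phi_t(B)$.

Let $\ell$ be $1$ plus the total length of $\partial B$, $\partial Q$, $\Phi_T(\partial B)$ and $\Phi_T(\partial Q)$. Then
$$T\le C(\gamma,K,R)\,\ell^2 .$$

*Proof.* Take $R\ge 3K$. Constants $C$ depend only on $K$, and constants $C_R$ also on $R$. Write $B_t=\Phi_t(B)$ and $Q_t=\Phi_t(Q)$, and let $f_Q$ denote the mean of $f$ over $Q$.

Averaging over $E$ and using (H1) and (1), we find $x_0\in E$ whose trajectory $\xi(t)=\Phi_t(x_0)$ satisfies
$$\frac1T\int_0^T\langle\xi\rangle\,dt+\sum_{t\in\{0,T\}}\Big(\langle\xi(t)\rangle+\frac1\ell\int_{\partial Q_t}\frac{|dy|}{|y-\xi(t)|}\Big)\le C.\tag{2}$$

**Step 1: the action.** Put
$$\lambda=\tfrac12(y_1dy_2-y_2dy_1),\qquad S(z)=-\int_0^T\sigma(t,\Phi_tz)\,dt .$$
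Cartan's formula gives $\mathcal L_u\lambda=-d\sigma$, so $dS=\Phi_T^*\lambda-\lambda$. Since $|Q_t|\ge\pi R^2$, the mean of $\log\langle y\rangle$ over $Q_t$ is at least $\log R-\frac12$. By (H3) and (2),
$$S(x_0)-S_Q\ge T(\gamma\log R-\gamma-C).\tag{3}$$

**Step 2: action and winding.** Let $w(x,z)$ be the increment of $\arg(\Phi_tx-\Phi_tz)$ over $[0,T]$, and put
$$W(z)=\frac1{2\pi}\int_Bw(x,z)\,dx .$$
The function $w$ is bounded and smooth off the diagonal, with gradient $O(|x-z|^{-1})$. Differentiating under the integral gives
$$dW=\Phi_T^*\lambda_T-\lambda_0,\qquad \lambda_t(y)=\frac1{2\pi}\int_{B_t}d_y\arg(y-x)\,dx .$$

The form $\lambda_t$ is the Biot–Savart field of $1_{B_t}$. Thus it is continuous, $|\lambda_t|\le CR$, and $\lambda-\lambda_t$ is curl-free and divergence-free in $B_t$. Hence $\lambda-\lambda_t=dh_t$ with $h_t$ harmonic in $B_t$.

For $t\in\{0,T\}$ we have $|y|\le C\ell$ on $B_t$, because $\xi(t)\in B_t$. The maximum principle and integration along $\partial B_t$ give $\operatorname{osc}h_t\le C_R\ell^2$. Since $S-W-h_T\circ\Phi_T+h_0$ is constant on $B$,
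$$S(x_0)-S_Q\le W(x_0)-W_Q+C_R\ell^2.\tag{4}$$

Put $n(x,x')=w(x,x_0)-w(x,x')$. We have
$$|\partial_t\arg(\Phi_tx-\Phi_tz)|\le C/|\Phi_tx-\Phi_tz| .$$
By (1), the set $B\setminus Q$ therefore contributes at most $CT$ to $|W(z)|$, for any $z$. Consequently
$$W(x_0)-W_Q\le CT+\frac1{2\pi|Q|}\iint_{Q\times Q}|n|.\tag{5}$$

**Step 3: moving the core particle to the origin.** Choose $\chi\in C_c^\infty(D_4)$ with $0\le\chi\le1$, $\chi=1$ on $D_1$, and $|\nabla\chi|\le\frac12$. Set
$$g_t(y)=y-\chi(y/\langle\xi\rangle)\,\xi,\qquad Y_t=g_t\circ\Phi_t .$$
Then $|Dg_t-I|\le\frac12$. So $g_t$ is a $2$-bi-Lipschitz diffeomorphism that turns each chord by at most $\pi/6$. Also $Y_t(x_0)=0$.

Clearly $\langle g_t(y)\rangle\le2\langle\xi\rangle\langle y\rangle$. The derivative $\partial_tg_t$ is bounded by $3|\dot\xi|\le C$, and it vanishes unless $|y|\le4\langle\xi\rangle$, in which case $\langle g_t(y)\rangle\le 6\langle\xi\rangle$. Hence (H2) gives
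$$|\dot Y|\le C\langle\xi\rangle/\langle Y\rangle+2/R.\tag{6}$$

**Step 4: using that $Q$ is simply connected.** Since $Y\ne0$ on $[0,T]\times\overline Q$, it has a continuous logarithm there. For $x,x'\in\overline Q$ write $Y=Y_t(x)$, $Y'=Y_t(x')$ and $Z=\log Y-\log Y'$. We have $|Y-Y'|\le\max(|Y|,|Y'|)\,|Z|$ and $\operatorname{Re}Z=\log|Y/Y'|$. Thus
$$\frac1{|Z|}\le1+\frac{|Y|}{|Y-Y'|},\qquad |Z|\ge\big|\log|Y/Y'|\big|.\tag{7}$$

The function
$$\frac{YZ}{Y-Y'}=\frac Z{1-e^{-Z}}$$
extends continuously by $1$ to the diagonal $x=x'$, and it never vanishes on $[0,T]\times\overline Q\times\overline Q$. Let $\beta_t(x,x')$ be its continuous argument that vanishes on the diagonal. By Step 3, the increment of $\arg\frac Y{Y-Y'}$ differs from $n$ by at most $4\pi/6$. Therefore
$$|n|\le\pi+|\beta_0|+|\beta_T|+\int_0^T|\dot Z/Z|\,dt.\tag{8}$$

For fixed $x'\in Q$, the function $\beta_t$ is harmonic in $Y\in Y_t(Q)$ and vanishes at $Y'$. So $|\beta_t|$ is at most its total variation along the boundary. By (7),
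$$|\beta_t|\le2\int_{Y_t(\partial Q)}\Big(\frac1{|Y|}+\frac1{|Y-Y'|}\Big)|dY| .$$
Using (1), (2) and the bi-Lipschitz bound on $g_t$, we obtain
$$\iint_{Q\times Q}(|\beta_0|+|\beta_T|)\le C_R\ell.\tag{9}$$

**Step 5: the remaining rotation is slow.** Fix $t$ and let $I(x)=\int_Q|Z|^{-1}dx'$. By symmetry,
$$J(t):=\iint_{Q\times Q}|\dot Z/Z|\le2\int_Q\frac{|\dot Y|}{|Y|}\,I(x)\,dx .$$
The image of Lebesgue measure under $Y_t$ has density at most $4$. By (1) and (7),
$$I\le C(R^2+R|Y|).$$

Let $L=\exp\sqrt{\log R}$. If $|Y|\le R/L^2$, this improves to $I\le CR^2/\log L$. Indeed, $|Z|\ge\log L$ where $|Y'|\ge R/L$. The other $x'$ form a set of measure at most $CR^2/L^2$, which contributes at most $CR^2/L^2$ by (1) and (7).

Now insert (6). The term $2/R$ contributes at most $CR^2$ to $J$. The other term contributes at most $C\langle\xi\rangle$ times
$$\frac{R^2}{\log L}\int_{D_R}\frac{dY}{\langle Y\rangle|Y|}+\int_{Y_t(Q)\setminus D_{R/L^2}}\Big(\frac{R^2}{|Y|^2}+\frac R{|Y|}\Big)dY\le CR^2\Big(\frac{\log R}{\log L}+\log L\Big).$$
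In the last integral, the part $|Y|\ge R$ is bounded using $|Y_t(Q)|\le CR^2$. Hence
$$J(t)\le C\langle\xi(t)\rangle R^2\sqrt{\log R}.$$

Combining this with (2)–(5), (8) and (9) gives
$$T\big(\gamma\log R-\gamma-C\sqrt{\log R}\big)\le C_R\ell^2 .$$
The bracket is at least $1$ for $R\ge R_0(\gamma,K)$. ∎

## 3. Proof of Theorem 1

**Lemma 6.** Suppose $\int\varpi=\Gamma$ and
$$\|\varpi\|_\infty+\int\langle y\rangle|\varpi|+\sup_{r>0}r^2\|\varpi\|_{L^1(|y|>r)}\|\varpi\|_{L^\infty(|y|>r)}\le A .$$
Then $\psi_\varpi=\frac1{2\pi}\log|\cdot|*\varpi$ satisfies
$$\Big|\psi_\varpi-\frac\Gamma{2\pi}\log\langle y\rangle\Big|+\langle y\rangle|\nabla\psi_\varpi|\le C(A).$$

*Proof.* The first bound follows from
$$\big|\log|y-z|-\log\langle y\rangle\big|\le C+\log\langle z\rangle+\log^+(1/|y-z|).$$
For the second, recall that $\|\nabla\psi_f\|_\infty\le C(\|f\|_1\|f\|_\infty)^{1/2}$. This suffices for $|y|\le1$. For $|y|>1$, apply it to the part of $\varpi$ outside $D_{|y|/2}$. The part inside contributes at most $C\|\varpi\|_1/|y|$. ∎

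### The perturbation

Given $\rho$ and $R$, let $B^+$ be the centred disc of area $\pi R^2+\pi\rho^2+1$, and let $B^-$ be a slightly smaller centred disc. Slit the annulus $B^-\setminus\overline{D_\rho}$ along a radius. Inside the slit annulus choose smooth Jordan domains
$$Q^-\Subset Q^+\Subset B^-\setminus\overline{D_\rho},\qquad |Q^-|\ge\pi R^2 .$$
Choose $f\in C_c^\infty$ with $0\le f\le1$ such that:

* $f=1$ on $\overline{Q^-}\cup\partial B^+$;
* $f=0$ on $\overline{B^-}\setminus Q^+$;
* $f$ is radial and nonincreasing outside $B^+$.

Suppose that $\omega_0\in\mathcal S$ satisfies
$$|\omega_0-\varepsilon f|<\varepsilon/4\quad\text{on }\overline{B^+}\setminus D_\rho.\tag{10}$$
By Sard's theorem, almost every level in $(\varepsilon/4,3\varepsilon/4)$ is regular. Such a level set separates the two boundary components of each annulus $Q^+\setminus Q^-$ and $B^+\setminus B^-$. It therefore contains the boundaries of smooth Jordan domains $Q$ and $B$ with
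$$Q^-\subset Q\subset Q^+,\qquad B^-\subset B\subset B^+ .$$

Apply the coarea formula to $\omega_0$ on $B^+$ and to $\omega(T)$ on $\Phi_T(B^+)$. For each $T$, the level can then be chosen so that
$$\ell\le C_{\rho,R,\varepsilon}\big(1+N(\omega_0)+N(\omega(T))\big).\tag{11}$$

### Proof of (b)

Nonzero compactly supported functions are dense in $\mathcal S_+$. Fix such a function $\bar\omega$, supported in $D_\rho$, with integral $\Gamma>0$. Let $E$ be a disc on which $\bar\omega\ge2m>0$. Consider all $\omega_0\in\mathcal S_+$ with
$$\|\omega_0-\bar\omega\|_\infty+\int\langle x\rangle^2|\omega_0-\bar\omega|<\min(m,\Gamma/2).\tag{12}$$

The quantities $\|\omega\|_\infty$, $\int\omega$ and $\int\langle y\rangle^2\omega$ are conserved, and $\omega\ge0$. Thus Lemma 6 applies uniformly in $t$ and $\omega_0$. Also
$$m\int_E\langle\Phi_t\rangle\le\int\langle x\rangle^2\omega_0 .$$
Hence (H1)–(H3) hold for the domains above, with $\gamma=\Gamma/4\pi$ and with $K$ independent of $R$.

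Fix $R=R_0(\gamma,K)$ and the corresponding $f$. For every small $\varepsilon$, conditions (10) and (12) define a relatively open neighbourhood of $\bar\omega+\varepsilon f$. On it, Proposition 5 and (11) give
$$\sqrt T\le C\big(1+N(\omega_0)+N(\omega(T))\big)\qquad\text{for every }T>0 .$$
The union of these neighbourhoods is open and dense in $\mathcal S_+$. ∎

### Proof of (a)

The sets
$$\mathcal F_n=\{\omega_0\in\mathcal S:\ N(\omega(t))\le n\text{ for all }t\ge0\}$$
are closed. By Baire's theorem, it suffices to show that each has empty interior. Suppose that $\mathcal F_n$ does not.

Its interior then contains some $\bar\omega\in C_c^\infty$ with $\Gamma=\int\bar\omega\ne0$. By the symmetry $\omega(x_1,x_2)\mapsto-\omega(x_1,-x_2)$, we may assume $\Gamma>0$. Add a small positive radial ring outside the support. We may then also assume that, for some $\rho\ge2$, $\bar\omega$ is supported in $\overline{D_\rho}$ and is radial and strictly decreasing on $\rho-1\le|x|\le\rho$. Let $m>0$ be its value at radius $\rho-1$, and put $E=D_{\rho-1}$.

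For any $R$ and the corresponding $f$, we have $\omega_0=\bar\omega+\varepsilon f\in\mathcal F_n$ when $\varepsilon$ is small. Below, $C$ depends only on $\bar\omega$ and $n$, while $C_f$ may also depend on $R$ and $f$. Neither depends on $\varepsilon$ or $t$.

**The gradient bound confines the vortex.** Let $\Phi_t$ be the flow of $\omega_0$, and put $\varpi(t)=\bar\omega\circ\Phi_t^{-1}$. We have
$$\int_{\Phi_t(D_\rho)}|\nabla\omega(t)|\le(\pi\rho^2+1)n .$$
Let $0<\mu\le m$. By the coarea formula, some circle in $\rho-1<|x|<\rho$ on which $\bar\omega<\mu$ has an image of length at most $C/\mu$. This image surrounds $\Phi_t(E)$ and every point where $|\varpi(t)|\ge\mu$. It follows that
$$\operatorname{diam}\Phi_t(E)\le C,\qquad|\varpi(t,y)|\le C/\langle y-\Phi_t(0)\rangle.\tag{13}$$
The same argument, applied to level circles of $\varepsilon f$ outside $B^+$, gives
$$\operatorname{diam}\Phi_t(B^+)\le C_f/\varepsilon.\tag{14}$$

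**A moving frame.** Let $X(t)=\Gamma^{-1}\int y\,\varpi(t,y)\,dy$. The support of $\varpi(t)$ has area at most $\pi\rho^2$, so (13) gives $|X(t)-\Phi_t(0)|\le C$. Since $\int\varpi\nabla^\perp\psi_\varpi=0$, only the velocity induced by the perturbation moves $X$. Thus $|\dot X|\le C_f\varepsilon$.

Replace $\Phi_t$ by $\Phi_t-X(t)+X(0)$, and translate $\varpi$ accordingly. Lengths are unchanged, and now $|\Phi_t(0)|\le C$. The new flow has stream function $\psi_\varpi+\psi'$, where
$$\psi'(t,0)=0,\qquad|\nabla\psi'|\le C_f\varepsilon .$$

**The hypotheses of Proposition 5.** By (13) and the bound on the area of the support, Lemma 6 applies to $\varpi(t)$ with $A=C$. So (H1) and (H2) hold with $K=C$, once $C_f\varepsilon\le1/R$.

By (14), $|y|\le C_f/\varepsilon$ on $\Phi_t(B^+)$. On this set, for small $\varepsilon$,
$$|\psi'-\tfrac12y\cdot\nabla\psi'|\le2C_f\varepsilon|y|\le1+\frac\Gamma{4\pi}\log\langle y\rangle .$$
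Indeed, the middle term is at most $2C_f^2$, and it exceeds $1$ only when $|y|>1/(2C_f\varepsilon)$. Hence (H3) holds with $\gamma=\Gamma/4\pi$ and $K=C$.

Since $\gamma$ and $K$ do not depend on $R$, we may choose first $R=R_0(\gamma,K)$, then $f$, then $\varepsilon$. By (11), $\ell$ is bounded independently of $T$. This contradicts Proposition 5 for large $T$. ∎

## 4. Proof of Theorem 4

Since $|F_z|^2-|F_{\bar z}|^2=1$, we have $|F_z|\ge1$ and $4|F_z|^2=2+|DF|^2$.

### The torus

The graph $\Sigma_0$ of $F$ is Lagrangian in $\Omega\times\Omega$ for the difference of the two area forms. We use the flat case of a theorem of M.-T. Wang [W, Theorem 1.1]:

> The mean curvature flow $\Sigma_s$ of the graph of a symplectomorphism between flat two-dimensional tori exists smoothly for all $s\ge0$. Each $\Sigma_s$ is the graph of a symplectomorphism $F_s$, and $\Sigma_s$ converges smoothly to a minimal Lagrangian surface.

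Continue $\theta$ to a branch $\theta_s$ of $\arg\partial_zF_s$. In coordinates $(z,z')$ on $\Omega\times\Omega$, the holomorphic volume form $dz\wedge d\bar z'$ restricts to $\overline{\partial_zF_s}\,dz\wedge d\bar z$. Thus $\theta_s$ is the Lagrangian angle, up to sign and an additive constant. The area element is $d\mu=2|\partial_zF_s|\,dx$.

Let $H$ be the mean curvature vector and $\mathrm{II}$ the second fundamental form. In the normal parametrization, the standard identities are (see [TY])
$$|\nabla\theta|=|H|,\qquad\partial_s\theta=\Delta\theta,\qquad\frac d{ds}|\Sigma_s|=-\int|H|^2d\mu .$$
Since $\Sigma_s$ is a torus in a flat space, the Gauss equation and Gauss–Bonnet give
$$\int|\mathrm{II}|^2d\mu=\int|H|^2d\mu .$$

Let $\nu=dx_1\wedge dx_2$ be the area form of the first factor, and write $\nu|_{\Sigma_s}=\eta\,d\mu$. Then $0<\eta\le\frac12$. Since $\nu$ is parallel, $|\nabla\eta|\le\sqrt2\,|\mathrm{II}|$.

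Put $f(r)=\sqrt{1+(r-c)^2}$, so that $|f'|,|f''|\le1$. By Cartan's formula and integration by parts,
$$\begin{aligned}\frac d{ds}\int_{\Sigma_s}f(\theta)\,\nu&=\int f'(\theta)\,\Delta\theta\,\eta\,d\mu+\int f(\theta)\,d(\iota_H\nu)\\&=-\int\big(f''\eta|\nabla\theta|^2+f'\nabla\theta\cdot\nabla\eta\big)d\mu-\int f'\,d\theta\wedge\iota_H\nu .\end{aligned}$$
Its absolute value is at most $(\frac12+\sqrt2+1)\int|H|^2d\mu\le-3\frac d{ds}|\Sigma_s|$. Therefore
$$\int_\Omega|\theta-c|\,dx\le\int_\Omega f(\theta_s)\,dx+3|\Sigma_0|-3|\Sigma_s| .$$

Smooth convergence to a minimal surface gives $\operatorname{osc}\theta_s\to0$. Take $s$ large and let $c$ be a value of $\theta_s$. Then $\int_\Omega f(\theta_s)\le2|\Omega|\le|\Sigma_s|$, and so
$$\inf_c\int|\theta-c|\le3|\Sigma_0|=6\int|F_z|\le5\int|DF|.\tag{15}$$

### Bounded domains

We make $F$ the identity near $\partial\Omega$, at a cost independent of $F$.

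Let $L$ be the length of $\partial\Omega$. Take collar coordinates $(p,q)\in(\mathbb R/L\mathbb Z)\times[0,q_0)$ with area form $dp\wedge dq$ and $\partial\Omega=\{q=0\}$. Write $F=(P,Q)$ near the boundary. Then $Q(p,0)=0$ and $P(p,0)=p+g(p)$, where $g$ is periodic and $1+g'>0$. We choose the lift so that $|g|\le2L$.

Since $\partial_qQ>0$ on the boundary, $(p,Q)$ are also coordinates near it. The form $(q-Q)\,dp+(P-p)\,dQ$ is closed, and its restriction to the boundary vanishes. Hence it equals $dV$, where
$$V=Q\,g(p)+Q^2w(p,Q)$$
with $w$ smooth.

Choose smooth functions $\varphi$ and $\chi$ that vanish near $0$, with $\varphi(r)=r$ and $\chi(r)=1$ for $r\ge1$. We can arrange $\int|\varphi''|\le3$ and $0\le\varphi'\le1+\delta$, where $\delta>0$ is so small that $1+(1+\delta)g'>0$. For small $h$ put
$$U=h\varphi(Q/h)\,g(p)+\chi(Q/h)\,Q^2w(p,Q).$$

In the layer $0\le Q\le h$, with error constants depending on $F$,
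$$j:=1+U_{pQ}=1+\varphi'g'+O(h),\qquad U_{pp}=O(h),\qquad U_{QQ}=h^{-1}\varphi''g+O(1).$$
Thus $j$ is bounded below by a positive constant. The relations
$$q=Q+U_p,\qquad P=p+U_Q$$
are therefore increasing in $Q$ and in $p$ respectively, and they define an area-preserving diffeomorphism $F_h$. It equals $F$ outside the layer and is the identity near $\partial\Omega$. In the layer,
$$DF_h=\frac1j\begin{pmatrix}j^2-U_{pp}U_{QQ}&U_{QQ}\\-U_{pp}&1\end{pmatrix},\qquad dp\,dq=j\,dp\,dQ .$$

All entries are $O(1)$ except $U_{QQ}/j$, whose $L^1$ norm is at most $6L^2+O(h)$. Hence
$$\int_\Omega|DF_h|\le\int_\Omega|DF|+C_\Omega+O(h).$$

Extend $F_h$ by the identity to a square torus containing $\overline\Omega$. The function $\arg\partial_zF_h$ has a continuous branch that vanishes outside $\Omega$. On $\Omega$ minus the layer, this branch differs from $\theta$ by a constant. Apply (15) and let $h\to0$. The additive constant is absorbed because $|DF|\ge\sqrt2$. ∎

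## 5. Proofs of Theorem 2 and Corollary 3

### The rotation identity

We need the identity of [AS] in pointwise form, so we derive it. Along a trajectory, write $M=D\Phi_t$ and $A=Du(t,\Phi_t)$ as
$$Mv=av+b\bar v,\qquad Av=\tfrac i2\omega_0v+s\bar v\qquad(v\in\mathbb C).$$
Then $|a|^2-|b|^2=1$, $\det A=\omega_0^2/4-|s|^2$, and $|A|^2=\omega_0^2/2+2|s|^2$. Let $\theta=\arg a$, chosen continuously with $\theta|_{t=0}=0$.

The equation $\dot M=AM$ gives $\dot a-\frac i2\omega_0a=s\bar b$. Taking squared moduli and dividing by $|a|^2$, we obtain
$$\omega_0\dot\theta=\det A+e,\qquad e:=\frac{|\dot a|^2+|s|^2}{|a|^2}=\frac{|A|^2+|AM|^2}{2+|M|^2}.\tag{16}$$
The last equality uses $|\dot a|^2-|\dot b|^2=\det(AM)=\det A$.

We can also write $e=\operatorname{tr}(A\Pi A^T)$, where $\Pi=(I+MM^T)/(2+|M|^2)$ is positive with trace one. So $\sqrt e$ is at least the smaller singular value of $A$. Altogether,
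$$|\dot a/a|\le\sqrt e,\qquad e\ge\frac{\omega_0^2}{8|a|^2},\qquad|\det A|\le|A|\sqrt e.\tag{17}$$

Let $m$ be the mean of $\omega_0$, and put
$$\mathcal D(t)=\int e\,dx,\qquad\Lambda(t)=\int(\omega_0-m)\,\theta\,dx .$$
Theorem 4 applies to $\Phi_t$, by approximation with smooth data. It gives
$$\Lambda(t)\le C_\Omega\|\omega_0-m\|_\infty\,G(t).\tag{18}$$

### Convex domains

Let $\kappa\ge0$ be the curvature of $\partial\Omega$, and place the origin so that $\Omega\subset D_r$. We have $\operatorname{div}(u\cdot\nabla u)=-2\det Du$ in $\Omega$, and $(u\cdot\nabla u)\cdot n=-\kappa|u|^2$ on $\partial\Omega$. Testing against $1$ and $|x|^2/2$ gives
$$\int\det Du=\frac12\oint\kappa|u|^2\ge0,\qquad\int|u|^2=-\int|x|^2\det Du+\frac12\oint|x|^2\kappa|u|^2 .$$
These identities extend to $C^1$ fields by approximation.

Since $|Du|^2=\omega^2-2\det Du$, the first identity gives $\|Du\|_2\le\|\omega_0\|_2$. Both identities, conservation of energy and (17) now give
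$$\|u_0\|_2^2\le2r^2\int|\det Du|\le2r^2\|\omega_0\|_2\sqrt{\mathcal D}.$$
Thus $\sqrt{\mathcal D(t)}\ge d_0$ at all times. By (16) and $|\dot\theta|\le\sqrt e$,
$$\Lambda'\ge\mathcal D-|m||\Omega|^{1/2}\sqrt{\mathcal D}\ge d_0\big(d_0-|m||\Omega|^{1/2}\big)>0 .$$
With (18), this proves Theorem 2(b).

In a centred disc, the solution with datum $\omega_0-m$ has flow $e^{-imt/2}\Phi_t$, and hence the same $G$. So (a) follows from (b).

### The torus

Here $m=0$ and $\int\det Du=0$, so $\Lambda'=\mathcal D\ge0$.

**The averaged bound.** Hölder's inequality and (17) give
$$\Big(\int|\omega_0|^{2/3}\Big)^3\le8\,\mathcal D\,G^2 .$$
Let $\overline G=\frac1T\int_0^TG$. Jensen's inequality yields $\Lambda(T/2)\ge cT/\overline G^{\,2}$. Monotonicity of $\Lambda$ and (18) yield $\overline G\ge c\Lambda(T/2)$. Hence $\overline G\ge cT^{1/3}$.

**Divergence.** If $\Lambda\to\infty$, then $G\to\infty$ by (18). Otherwise $\int_0^\infty e\,dt<\infty$ for almost every $x$. Take such an $x$ with $\omega_0(x)\ne0$. By (17), $|a|^{-2}$ is integrable in time. So is its derivative, which is bounded by $|a|^{-2}+e$. Hence $|a|\to\infty$, and Fatou's lemma gives $G\to\infty$.

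**The dichotomy.** Suppose that no bound $G\ge ct$ holds. Then $\liminf G(t)/t=0$, and (18) gives $\liminf\frac1t\int_0^t\mathcal D=0$. We can therefore choose $t_k\to\infty$ with
$$\int_{t_k-k}^{t_k+k}\mathcal D\le k^{-2}.$$
Since the vorticity is bounded, along a subsequence $u(t_k)\to v$ uniformly. The field $v$ is continuous, divergence-free and of mean zero. It is nonzero by conservation of energy.

The pressure satisfies $\Delta p=2\det Du$, so $\|\nabla p\|_1\le C\sqrt{\mathcal D}$ by (17). The lifted maps $X_k(t)=\Phi_{t_k+t}\circ\Phi_{t_k}^{-1}$ thus satisfy $\ddot X_k\to0$ in $L^1_{\rm loc}(\mathbb R\times\mathbb R^2)$. By Yudovich's estimates, they and their inverses are equicontinuous on bounded time intervals. Their limit $x\mapsto x+tv(x)$ is therefore injective on $\mathbb R^2$ for every $t\in\mathbb R$.

It follows that $v(x)-v(x')$ is never a nonzero multiple of $x-x'+\mathbf k$ with $\mathbf k\in2\pi\mathbb Z^2$. Hence the direction of $v(x)-v(x')$ is locally constant where this difference is nonzero. Otherwise it would sweep out an arc on a small connected neighbourhood. For a long lattice vector $\mathbf k$ pointing into that arc, the function $(v(x)-v(x'))\wedge(x-x'+\mathbf k)$ would change sign and so vanish, which is impossible.

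Fix a point $z$ at which $v$ is not locally constant. Suppose that $v(z')$ and $v(z'')$ both differ from $v(z)$. Choose $x$ close to $z$ with $v(x)\ne v(z)$. By the previous paragraph, $v(z')$ and $v(z'')$ both lie on the line through $v(z)$ and $v(x)$. So the range of $v$ lies on a line, which passes through $0$ because $v$ has mean zero.

Thus $v=U(x)\mathbf e$ for a constant vector $\mathbf e$, and $\operatorname{div}v=0$ gives $\mathbf e\cdot\nabla U=0$. That is, $v$ is a shear flow. This proves Theorem 2(c). ∎

### Proof of Corollary 3

We use the high-frequency perturbation argument of Koch [K], in Baire form as in [AS]. We have
$$\|\nabla\omega(t)\|_1=\int|D\Phi_t\nabla^\perp\omega_0|\,dx .$$
Hence the sets
$$\mathcal F_n=\{\omega_0\in X:\ \|\nabla\omega(t)\|_1\le ng(t)\text{ for all }t\ge0\}$$
are closed.

Suppose that $\mathcal F_n$ has an interior point $\omega_0$, which we may take to be nonconstant. For some $\varepsilon>0$, all the data $\omega_0+\varepsilon k^{-1}\sin(kx_j)$, with $k\in\mathbb N$ and $j=1,2$, belong to $\mathcal F_n$. As $k\to\infty$ they converge to $\omega_0$ in a Hölder norm, so their flows converge to $\Phi_t$ in $C^1$. The triangle inequality gives, in the limit,
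$$\frac{2\varepsilon}\pi\int|D\Phi_t\,\mathbf e_j^\perp|\le2ng(t),\qquad j=1,2 .$$
Thus $G\le Cg$, contradicting Theorem 2. Baire's theorem completes the proof. ∎
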